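\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Exclusion with asymmetric bond disorder]{Sinai localization and
subballistic limits for a tagged particle in the exclusion process with
asymmetric bond disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Attach to the bonds of $\bb Z$ i.i.d.\ uniformly elliptic pairs
$(p_x,q_x)$, and let particles subject to exclusion jump from $x$ to
$x+1$ at rate $p_x$ and back at rate $q_x$. We determine the scaling
limits of the density profile and of a tagged particle, at positive
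density, when the local drift takes both signs. If $E\log(q_0/p_0)=0$,
Sinai's theorem survives the interaction: the position of the tagged
particle divided by $(\log t)^2$ converges in law and is asymptotically a
function of the environment. The profile converges to the unique solution
of an evolution problem in a Brownian potential. If $E\log(q_0/p_0)<0$,
$E(q_0/p_0)^\kappa=1$ and a non-lattice condition holds, the scale is
$t^{2\kappa/(1+2\kappa)}$, the profile is given by a variational formula
over a Poisson process of bottlenecks, and the tagged particle has a
Weibull limit.
\end{abstract}

\maketitle

\section{Introduction}

The motion of a particle in a disordered one-dimensional medium is well
understood as long as the particle is alone. Let it jump from $x$ to $x+1$
at rate $p_x$ and back at rate $q_x$, the pairs $(p_x,q_x)$ being i.i.d.,
and set $r_x=q_x/p_x$. If $\log r_0$ is centered and nondegenerate, Sinai
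\cite{Si} proved that the particle is found at a distance of order
$(\log t)^2$, near a point determined by the environment. If
$E\log r_0<0$ and $Er_0^\kappa=1$ for some $\kappa>0$, it travels a
distance $t^{\min(\kappa,1)+o(1)}$, with limit laws found by Kesten,
Kozlov and Spitzer \cite{KKS}. One would like to know what becomes of
these theorems when the particle belongs to a gas of positive density with
hard core interaction.

Jara and Landim \cite{JL} treated the symmetric case $p_x=q_x$. They
derived the hydrodynamic equation and a quenched central limit theorem for
a tagged particle. In that case the mean density solves a linear equation
and the environment homogenizes. Both features are lost when the drift
$p_x-q_x$ takes both signs.

The latter model has a long history in physics. Simulations of the
recurrent case go back to \cite{KB}. For the transient case, Ramaswamy and
Barma \cite{RB} and Tripathy and Barma \cite{TB} argued that a potential
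barrier of height $\Gamma$ fills up halfway and carries a current of order
$e^{-\Gamma/2}$; see \cite{BE} for an exactly solvable barrier. From this
picture Krug \cite{Kr} and Juh\'asz, Santen and Igl\'oi \cite{JSI}
predicted a separation into full and empty domains, whose size, in the
form given in \cite{JSI}, grows as $t^{2\kappa/(1+2\kappa)}$.

Rigorous results are fewer. Chayes and Liggett \cite{CL} studied the
stationary measures. The Euler limit of \cite{BG} is trivial here, since
the flux vanishes. Schmid \cite{Sc} and Lacoin and Yang \cite{LY}
estimated the mixing time on a segment in the transient case. The second
paper, which is the closest to ours, bounds from above the flow through a
trap by the predicted order, up to logarithmic factors. Scaling limits
have been proved for independent walks \cite{JP}, for zero-range processes
in a weak Sinai potential \cite{LS}, and for disorder attached to the
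particles \cite{GKS}. We are not aware of a nontrivial scaling limit for
the present model in either regime.

We obtain such limits in both. In the recurrent case the gas splits, on
the scale $(\log t)^2$, into lakes, each in equilibrium at its own level,
which spill into one another as $\log t$ grows. We characterize this
evolution and deduce Sinai's localization for the tagged particle. In the
transient case we prove the predicted coarsening law, identify the whole
limiting profile, and compute the law of the tagged particle.

Here is an outline of the method. A path argument shows that a particle
lying above a level $\mu$ and a hole lying below it annihilate in a time
$\exp\max|V-\mu|$, up to lower order factors, where $V$ is the potential.
In the recurrent case this forces every limiting profile to be made of
lakes. It does not tell how much mass each lake holds, which depends on
the whole history. To settle this point we prove that any limiting
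evolution lies below any limiting evolution in a slightly tilted
potential. The Cameron--Martin theorem then yields almost sure uniqueness.
The use of barriers is inspired by the theory of monotone schemes
\cite{BS} and by De Giorgi's approach to geometric flows \cite{BN}.

In the transient case the same estimate shows that only a few barriers
matter. We compute their capacity by reducing the dynamics to a birth and
death chain, in the spirit of \cite{BL}. The reduction uses currents
weighted by resistances, an idea taken from \cite{JL}, as is the passage
from the current to the tagged particle.

\section{Main results}

An environment is a sequence $\xi=\{(p_x,q_x):x\in\bb Z\}$ such that
\begin{equation}\label{ell}
\eps\le p_x,\,q_x\le\eps^{-1}
\end{equation}
for a fixed $\eps>0$. The exclusion process $\eta_t$ on $\{0,1\}^{\bb Z}$
has generator
\[
\mc Lf(\eta)=\sum_x\big\{p_x\eta(x)[1-\eta(x+1)]+q_x\eta(x+1)[1-\eta(x)]\big\}
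\{f(\eta^{x,x+1})-f(\eta)\},
\]
where $\eta^{x,y}$ is obtained by exchanging $\eta(x)$ and $\eta(y)$. We
call $\{x,x+1\}$ the bond $x$. The potential is defined by $V(0)=0$ and
$V(x+1)-V(x)=\log r_x$. Its increments are bounded by $K=2\log(1/\eps)$.
For $x<y$ we call $V(y)-V(x)$ a \emph{rise} and $V(x)-V(y)$ a
\emph{fall}.

The height function is determined by $h_0(0)=0$,
$h_t(x-1)-h_t(x)=\eta_t(x)$, and the rule that $h_t(x)-h_0(x)$ is the net
current through the bond $x$ up to time $t$. Tag the rightmost particle
initially in $(-\infty,0]$ and call $X_t$ its position. Particles keep
their order, so that
\begin{equation}\label{tag}
\{X_t>x\}=\{h_t(x)\ge1\}.
\end{equation}

Functions on $\bb Z$ are extended to $\bb R$ by linear interpolation. Fix
a measurable $\rho_0:\bb R\to[0,1]$. The initial configuration is
deterministic, may depend on the spatial scale $L$, and satisfies
\begin{equation}\label{init}
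\lim_{L\to\infty}L^{-1}h_0(Lu)=H_0(u):=-\int_0^u\rho_0(v)\,dv,\qquad u\in\bb R .
\end{equation}
Bernoulli product measures are covered by conditioning.

\subsection{The recurrent case}
Let $U$ be a continuous function on an interval $I$. A \emph{profile} is a
Lipschitz function $g$ on $I$ with $-1\le g'\le0$. For $s>0$, we say that
$g$ is \emph{$(U,s)$-stable} if there is a continuous $w:I\to[-s,s]$ such
that
\begin{equation}\label{stable}
\begin{gathered}
w+U\text{ is locally constant on }\{|w|<s\},\\
w\ne0\ \text{ and }\ -g'=\mb 1\{w>0\}\ \text{ almost everywhere.}
\end{gathered}
\end{equation}
A component of $\{|w|<s\}$ is a lake, filled up to the level $w+U$. It
ends where the potential is at distance $s$ from this level.

Let $I$ be compact and let $\mc S$ be a countable dense subset of
$(0,\infty)$. A family of profiles $\{H_s:s\in\mc S\}$ is a
\emph{$U$-evolution} on $I$ if:
\begin{itemize}
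\item[(a)] $H_s$ is $(U,s)$-stable, and $H_s\to H_0$ uniformly as
$s\downarrow0$.
\item[(b)] Let $s<s'<s''$ belong to $\mc S$, let $f$ be Lipschitz and let
$g$ be $(U+f,s'')$-stable. If $f$ is nonincreasing, then
$\max(H_{s'}-g)\le\max(H_s-g)$. If $f$ is nondecreasing, then
$\max(g-H_{s'})\le\max(g-H_s)$.
\end{itemize}
Thus the profile is stable at all times and never crosses a stable
barrier. Take $L=n^2$ in \eqref{init} and set
\[
V^n(u)=n^{-1}V(n^2u),\qquad h^n_s(u)=n^{-2}h_{e^{ns}}(n^2u).
\]

\begin{theorem}\label{t1}
Let $B$ be a two-sided Brownian motion of variance $\sigma^2>0$. For
almost every path $B$ the following statements hold.
\begin{itemize}
\item[(i)] On each compact interval $I$ with rational endpoints there is a
unique $B$-evolution $H^I$.
\item[(ii)] As $I\uparrow\bb R$, $H^I_s$ converges locally uniformly to a
$(B,s)$-stable profile $H_s$, which is a measurable function of $B$.
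\item[(iii)] For every sequence of environments satisfying \eqref{ell}
with $V^n\to B$ locally uniformly, all initial data satisfying
\eqref{init} and all $s\in\mc S$, $h^n_s\to H_s$ locally uniformly, in
probability.
\end{itemize}
\end{theorem}

By (iii), $H_s$ does not depend on the choice of $\mc S\ni s$. Assume that
the pairs $(p_x,q_x)$ are i.i.d., with law $P$, and that
\begin{equation}\label{rec}
E\log r_0=0,\qquad E(\log r_0)^2=\sigma^2>0 .
\end{equation}
By the theorems of Donsker and Skorokhod,
$(V^n,h^n_{s_1},\dots,h^n_{s_j})$ then converges in law to
$(B,H_{s_1},\dots,H_{s_j})$. The same is true for any elliptic environment
whose potential obeys the invariance principle, such as Sinai's original
one. Statements on random environments refer to the joint law of the
environment and the dynamics.

\begin{theorem}\label{t2}
Assume \eqref{rec} and $\rho_0\equiv\rho\in(0,1)$. For each $s>0$, $H_s$
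has almost surely a unique zero $Z_s$, and the finite dimensional
distributions of $\{X_{t^s}/(\log t)^2:s>0\}$ converge to those of $Z$ as
$t\to\infty$. There are functions $b_t(\xi)$ of the environment such that
\[
\frac{X_t-b_t(\xi)}{(\log t)^2}\longrightarrow0\quad\text{in probability.}
\]
The law of $Z_1$ is symmetric, has no atoms, and has a finite exponential
moment.
\end{theorem}

We do not have a closed formula for this law.

\subsection{The transient case}
Assume now that the pairs $(p_x,q_x)$ are i.i.d.\ and that
\begin{equation}\label{tra}
E\log r_0<0,\qquad P[r_0>1]>0,\qquad \log r_0\text{ is non-arithmetic.}
\end{equation}
Let $\kappa>0$ solve $Er_0^\kappa=1$. Take $L=N$ in \eqref{init} and set
$t_N=N^{1+1/(2\kappa)}$. For a set $\Pi\subset\bb R\times[0,\infty)$ define
\[
\Psi_\Pi(t,u)=\inf_{(v,c)\in\Pi}\big\{H_0(v)+ct+(v-u)^+\big\}.
\]
A point $(v,c)$ represents a bottleneck at $v$ which lets mass through at
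rate $c$.

\begin{theorem}\label{t3}
Assume \eqref{tra} and let $\rho_0$ be bounded away from $0$ and $1$. The
point processes $\Pi_N$ defined in \eqref{PiN}, which depend only on the
environment, satisfy
\[
N^{-1}h_{t\,t_N}(Nu)-\Psi_{\Pi_N}(t,u)\longrightarrow0
\]
in probability, uniformly on compact subsets of $(0,\infty)\times\bb R$.
They converge in law to a Poisson process $\Pi$ of intensity
$C_*\,dv\,d(c^{2\kappa})$, with $C_*\in(0,\infty)$ given by \eqref{Cstar}.
In particular, the rescaled height converges in law to $\Psi_\Pi$.
\end{theorem}

The slopes of $\Psi_\Pi(t,\cdot)$ are $0$ and $-1$. At time $t$ the gas is
therefore separated into empty and full domains of size
$t^{2\kappa/(1+2\kappa)}$.

\begin{theorem}\label{t4}
Under the assumptions of Theorem \ref{t3}, the finite dimensional
distributions of $\{N^{-1}X_{t\,t_N}:t>0\}$ converge to those of
\begin{equation}\label{Xlim}
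\min\Big\{ct+\int_0^v(1-\rho_0)\;:\;(v,c)\in\Pi,\ ct<\int_0^v\rho_0\Big\}.
\end{equation}
If $\rho_0\equiv\rho$, then for $y\ge0$
\[
\lim_{t\to\infty}\bb P\big[X_t>y\,t^{2\kappa/(1+2\kappa)}\big]
=\exp\Big\{-\frac{C_*(\rho y)^{1+2\kappa}}{(1+2\kappa)\rho(1-\rho)}\Big\}.
\]
\end{theorem}

The tagged particle is thus faster than an isolated one if $\kappa<1/2$,
slower if $\kappa>1/2$, and never ballistic.

\section{Hydrodynamic limit in the recurrent case}

This section contains the proof of Theorem \ref{t1}. We show that all
limit points are evolutions, and then that evolutions are unique.

\subsection{Monotonicity and frozen profiles}
The following facts are used throughout the article. The \emph{closed
system} on a finite interval of sites is obtained by suppressing the jumps
across the two end bonds, where the height is then constant. For each
number of particles it is reversible for the canonical measure
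$\pi(\eta)\propto\exp\{-\sum V(x)\eta(x)\}$, and
\begin{equation}\label{swap}
\pi[\eta(x)=1,\eta(y)=0]\le e^{V(y)-V(x)} .
\end{equation}
If a system on $L$ sites is stationary with law $\nu$, it enters a set
$\mc E$ as often as it leaves it. Hence
\begin{equation}\label{visit}
\bb P[\eta_t\in\mc E\text{ for some }t\le T]\le(1+CLT)\,\nu(\mc E).
\end{equation}

All processes are built from the same Poisson clocks, one for each
oriented bond. This coupling preserves the sitewise order of
configurations. It also preserves the order of heights: if $h\le h'$ and
$h(x)=h'(x)$, an upward move at $x$ allowed for $h$ is allowed for $h'$,
and a downward move allowed for $h'$ is allowed for $h$. Thus $h\le h'$
persists on an interval as long as it holds at the end bonds. This remains
true if the rates $q_x$ of $h'$ are decreased, by thinning the clocks.
Adding constants, we see that $\sup(h_t-h'_t)$ is nonincreasing for two
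infinite systems, or two closed systems on the same interval. We refer to
these properties as monotonicity.

In this subsection and the next, we fix a sequence of environments with
$V^n\to U$ locally uniformly.

\begin{lemma}\label{frozen}
Let $g$ be $(U,s)$-stable on a compact interval $I$ and let $s'<s$. The
closed system on $n^2I$ can be started so that
$\sup_{t\le e^{ns'}}\max_{u\in I}|n^{-2}h_t(n^2u)-g(u)|\to0$ in
probability. If $|w|=s$ at both ends of $I$, the same holds on $\bb R$ for
the infinite system, $w$ being extended by constants and $g$ accordingly.
\end{lemma}

\begin{proof}
Fix $s''\in(s',s)$. Finitely many components of $\{|w|<s\}$ meet the
compact set $\{|w|\le s''\}$. Set $W(x)=n\mu-V(x)$ if $x/n^2$ lies in one
of them, $\mu$ being the value of $w+U$ there, and $W(x)=nw(x/n^2)$
otherwise. Then $W(n^2\cdot)/n\to w$ uniformly. Start from the product
measure $\nu$ with densities $(1+e^{-W(x)})^{-1}$, and from the height
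$\lfloor n^2g\rfloor$ at the left end.

Suppress the bonds across which $W+V$ is not constant. The measure $\nu$
is reversible for the resulting dynamics. For large $n$, a suppressed bond
$x$ has $|w(x/n^2)|>s''$, so that
$\nu[\eta(x)\neq\eta(x+1)]\le e^{-n(s''-o(1))}$. By \eqref{visit}, with
probability tending to one the suppression has no effect up to time
$e^{ns'}$. By Hoeffding's inequality, the $\nu$-probability that the
rescaled height is at distance more than $a>0$ from $g$ is at most
$e^{-c(a)n^2}$ for large $n$. A second use of \eqref{visit} proves the
first claim. For the second one, extend the configuration by ones where
$w=s$ and by zeros where $w=-s$, and treat the end bonds as suppressed.
\end{proof}

Call $U$ \emph{admissible} if it is monotone on no interval and all its
level sets are Lebesgue null. Brownian motion with a given drift is almost
surely admissible.

\begin{lemma}\label{apriori}
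Let $U$ be admissible and have both a rise and a fall larger than $2s$ in
a compact interval $J$. Consider the infinite system, or the closed system
on $n^2I$ with $I\supset J$. With probability tending to one,
$|h_t(x)-h_0(x)|\le(|J|+o(1))n^2$ for all $x\in n^2J$ and $t\le e^{ns}$.
\end{lemma}

\begin{proof}
There are $s_1>s$, $\mu$ and $[\alpha,\beta]\subset J$ such that
$U(\alpha)=\mu-s_1$, $U(\beta)=\mu+s_1$ and $|U-\mu|<s_1$ in between. Let
$w=\mu-U$ on $[\alpha,\beta]$, extended by constants. The corresponding
stable profile $g$ has slope $-1$ to the left of $J$ and $0$ to its right.
Hence $H_0-g$ attains its maximum in $J$, and
$\max(H_0-g)\le H_0(u)-g(u)+|J|$ for $u\in J$. Lemma \ref{frozen} and
monotonicity give the upper bound. The fall gives the lower bound in the
same way.
\end{proof}

\subsection{Limit points}
Consider the closed system on $n^2I$, where $I$ has rational endpoints.
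The laws of $\{h^n_s:s\in\mc S\}$ are tight in $C(I)^{\mc S}$, since these
functions are uniformly bounded and $1$-Lipschitz.

\begin{proposition}\label{limit}
If $U$ is admissible, every limit point is concentrated on
$U$-evolutions.
\end{proposition}

\begin{proof}
Let $H$ be distributed according to a limit point. Divide $I$ into short
intervals. Each has a positive rise and a positive fall, so Lemma
\ref{apriori} shows that $H_s\to H_0$ as $s\downarrow0$.

Let $f,g$ be as in (b), with $f$ nonincreasing. Multiplying $q_x$ by
$\exp n\{f((x+1)/n^2)-f(x/n^2)\}\le1$ gives elliptic environments whose
potentials converge to $U+f$, up to a constant. Let $h'$ be the process of
Lemma \ref{frozen} in these environments. Since $\max(h_t-h'_t)$ is
nonincreasing, $\max(H_{s'}-g)\le\max(H_s-g)$ almost surely. The profiles
$g$ in question form a separable set, so this holds for all of them at
once. The other half of (b) is symmetric.

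It remains to prove stability. Fix $s$ and let $\rho=-H_s'$. Let $\mu$ be
rational and let $J\subset I$ be a rational interval with
$\max_J|U-\mu|<s$. Apply Proposition \ref{relax} at time $e^{ns}$, with
the constant level $n\mu$ and $A=an$, for $a>0$ small. Summing over pairs
of sites and letting $n\to\infty$, then $a\downarrow0$, we get almost
surely
\begin{equation}\label{noinv}
\int_{J\cap\{U>\mu\}}\rho\ \cdot\int_{J\cap\{U<\mu\}}(1-\rho)=0 .
\end{equation}

Call $z$ a shore if it belongs to the supports of both $\rho\,du$ and
$(1-\rho)\,du$. On an interval without shores, $\rho\equiv0$ or
$\rho\equiv1$. For a shore $z$, let $C_z$ be the component of
$\{u\in I:|U(u)-U(z)|<s\}$ containing $z$. Taking $\mu$ slightly below and
slightly above $U(z)$ in \eqref{noinv}, we see that
\begin{equation}\label{lake}
\rho=\mb 1\{U<U(z)\}\quad\text{a.e.\ on }C_z .
\end{equation}
Hence a shore $z'\in C_z$ has $U(z')=U(z)$ and $C_{z'}=C_z$.

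Distinct sets $C_z$, $C_{z'}$ are disjoint. Indeed, suppose that they meet
and that $z<z'$. The left end $\alpha$ of $C_{z'}$ and the right end
$\beta$ of $C_z$ satisfy $z\le\alpha<\beta\le z'$, and $(\alpha,\beta)$
contains no shore. Say $\rho=0$ there, the other case being symmetric. By
\eqref{lake}, $U(\alpha)=U(z')+s$ and $U(\beta)=U(z)+s$. Now
$\alpha\in C_z$ gives $U(z')<U(z)$, while $\beta\in C_{z'}$ gives the
opposite.

By the uniform continuity of $U$, there are finitely many sets $C_z$. Put
$w=U(z)-U$ on $C_z$. At any other point put $w=s$ or $w=-s$, according to
whether $\rho=1$ or $\rho=0$ nearby. By \eqref{lake}, $w$ is continuous
and satisfies \eqref{stable}.
\end{proof}

\subsection{Uniqueness of evolutions}
Let $U_\theta(u)=U(u)-\theta u$. Any $w$ as in \eqref{stable} satisfies
\begin{equation}\label{mod}
|w(u)-w(v)|\le\operatorname{osc}_{[u,v]}U ,
\end{equation}
because it goes from $w(u)$ to $w(v)$ along a subinterval in whose
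interior $|w|<s$.

\begin{proposition}\label{comp}
Let $\theta>0$. If $H$ is a $U$-evolution and $\widetilde H$ is a
$U_\theta$-evolution on $I$, then $H_s\le\widetilde H_s$ for all
$s\in\mc S$.
\end{proposition}

\begin{proof}
Fix $s_0<s$ in $\mc S$. Choose $d>0$ such that $U$ and $U_\theta$
oscillate by less than $s_0$ on intervals of length $d$. Let $U'$ be $U$
or $U_\theta$, and let $g$ be $(U',s')$-stable, with $s'\ge s_0$ and
associated function $w$. Define
\[
\phi(u)=\theta\,\operatorname{sign}w(u)\,
\min\{d,\operatorname{dist}(u,\{w=0\})\}.
\]
This function is $\theta$-Lipschitz. By \eqref{mod}, $|\phi|=\theta d$
wherever $|w|=s'$. Therefore $w+\phi$ has the sign of $w$, and
$|w+\phi|<s'+\theta d$ only where $|w|<s'$. This shows that $g$ is
$(U'-\phi,s'+\theta d)$-stable.

Choose $s_0<s_1<\dots<s_m=s$ in $\mc S$ with gaps smaller than
$\theta d$. Since $U_\theta-\phi-U$ is nonincreasing, (b) applies to $H$
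with $g=\widetilde H_{s_i}$. Since $U-\phi-U_\theta$ is nondecreasing, (b)
applies to $\widetilde H$ with $g=H_{s_{i+1}}$. These two facts give
\[
\max(H_{s_i}-\widetilde H_{s_i})\ge\max(H_{s_{i+1}}-\widetilde H_{s_i})
\ge\max(H_{s_{i+1}}-\widetilde H_{s_{i+1}}).
\]
Thus $\max(H_s-\widetilde H_s)\le\max(H_{s_0}-\widetilde H_{s_0})$, which
vanishes as $s_0\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Fix $I$, $s\in\mc S$ and a rational $u\in I$. For $U\in C(I)$, consider
the environment with $p_x=1$ in which $V^n$ is, up to a constant, the
discretization of the largest $n$-Lipschitz minorant of $U$. It is
elliptic. Let $F(U)=\limsup_n\bb E[h^n_s(u)]$ for the closed system in
this environment. The function $F$ is bounded and Borel. If $U$ is
admissible, Proposition \ref{limit} shows that $U$-evolutions exist and
that $F(U)$ is an average of their values at $(s,u)$. By Proposition
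\ref{comp}, almost surely every $B$-evolution $H$ satisfies
\[
F(B_{-\theta})\le H_s(u)\le F(B_\theta)\quad\text{for all rational }\theta>0 .
\]
By the Cameron--Martin theorem, $E[F(B_\theta)-F(B_{-\theta})]\to0$ as
$\theta\to0$. Hence almost surely $H_s(u)=F(B)$ for every $B$-evolution.
This proves (i) and the measurability of $H^I$. By Proposition
\ref{limit}, the closed system converges to $H^I$ along any sequence of
environments with $V^n\to B$.

Almost surely, for each $j$, there are arbitrarily far on both sides of
the origin intervals of length $1/j$ in which $B$ has a rise and a fall
larger than $2s$. Choose rational intervals $I_j\uparrow\bb R$ with
endpoints in such intervals. By Lemma \ref{apriori} and monotonicity, the
rescaled height of the infinite system is within $1/j+o(1)$ of
$H^{I_j}_s$ on $I_j$, with probability tending to one. The same argument
for a large closed system gives $|H^I_s-H^{I_j}_s|\le1/j$ on $I_j$ for all
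large $I$. This proves the convergences in (ii) and (iii).

Finally, by \eqref{mod} the functions $w$ associated to $H_s^{I_j}$
converge locally uniformly along a subsequence. For the limit, $w+B$ is
locally constant on $\{|w|<s\}$, so $w\ne0$ almost everywhere. Hence
\eqref{stable} passes to the limit and $H_s$ is stable.
\end{proof}

\section{Hydrodynamic limit in the transient case}\label{sec4}

We turn to Theorem \ref{t3}. Here and in Section \ref{sec6},
\[
\lambda=\log N,\quad\Delta=\lambda^{1/4},\quad\delta=\lambda^{-1/4},\quad
k_0=\lceil\lambda^{1/2}\rceil,\quad k=\lceil\lambda^4\rceil,\quad\ell=k^2 .
\]
We fix a large $M$. The letters $C,c_0$ denote positive constants
independent of $N$.

\subsection{Bottlenecks}
Given numbers $W=(W_z)$ with $\sum e^{-|W_z|}<\infty$, let
$\zeta_z,\zeta'_z$ be independent Bernoulli variables of mean
$(1+e^{W_z})^{-1}$, and set
\[
\Phi(W)=\frac{\bb P[\sum_z(\zeta_z-\zeta'_z)=1]}{\bb P[\sum_z(\zeta_z-\zeta'_z)=0]}\,.
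\]
By Schwarz inequality, $\Phi\le1$. Isolating one term of the sum and using
the symmetry of the rest, we get $\Phi\ge\operatorname{Var}\zeta_z$ for
each $z$. Define $S_x$, $\mu_x$ and the \emph{capacity} $c(x)$ by
\begin{gather*}
e^{S_x+\mu_x}=\sum_{x\le z<x+k}\frac{e^{V(z)}}{p_z}\,,\qquad
e^{S_x-\mu_x}=\sum_{x-k\le z<x}\frac{e^{-V(z)}}{q_z}\,,\\
c(x)=e^{-S_x}\,\Phi\big(V(z)-\mu_x:|z-x|\le k_0\big).
\end{gather*}
Call $x$ a \emph{root} if $V(x)\ge\mu_x$ and $V(z)<\mu_z$ for
$x-k_0\le z<x$. By \eqref{ell}, $|\mu_x-\mu_{x-1}|\le C$. At a root we
thus have $0\le V(x)-\mu_x\le C$ and $c_0\le e^{S_x}c(x)\le1$. Let
\begin{equation}\label{PiN}
\Pi_N=\big\{\big(x/N,\,N^{1/(2\kappa)}c(x)\big):x\text{ is a root}\big\}.
\end{equation}

Set $A=C_1\log\lambda$, with $C_1$ so large that $\ell e^{-\kappa A}\to0$
and $\ell^3e^{-2A}\to0$. Set $S_*=\lambda/(2\kappa)-C_2\log\lambda$, where
$C_2$ is chosen in Lemma \ref{ordinary}. A \emph{bottleneck} is a root
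with $S_x\ge S_*$. Let $\Gamma_0=2S_*-3\log k$. An interval $[a,b]$ is a
\emph{ramp} if $b$ is the first site after $a$ with
$V(b)-V(a)\ge\Gamma_0$.

\begin{lemma}\label{env}
There is $\gamma>0$ such that, with probability tending to one, the
following holds in $[-3MN,3MN]$.
\begin{itemize}
\item[(E1)] $V(y)-V(x)\le C\lambda-\gamma(y-x)$ for $x<y$.
\item[(E2)] In any interval of length $4\ell$, at most $k/10$ sites are
\emph{covered}, that is, lie in some $[x,y]$ with $V(y)-V(x)>A$.
\item[(E3)] There are at most $\lambda^C$ ramps. For each ramp $[a,b]$,
$V(y)-V(x)\ge\gamma(y-x)-\Delta$ if $a\le x<y\le b$, and all rises in
$[a-10\ell,a]$ and in $[b,b+10\ell]$ are at most $\Delta$.
\item[(E4)] Bottlenecks are more than $9\ell$ apart. Each bottleneck $x$
lies in a ramp $[a,b]$ such that $S_x$, $V(b)-\mu_x$ and $\mu_x-V(a)$ all
equal $\lambda/(2\kappa)+O(\Delta)$. If $u<v$ and $V(v)-V(u)>2S_*+K$,
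then $(u,v)$ contains a bottleneck.
\end{itemize}
Moreover, $\Pi_N$ converges in law to $\Pi$.
\end{lemma}

We postpone the proof to the end of the section, and fix an environment
satisfying (E1)--(E4).

\subsection{Growth of the height}
\begin{lemma}\label{floor}
With probability tending to one, $h_{t'}(x)\ge h_t(x)-k$ for all
$|x|\le2MN$ and $t\le t'\le Mt_N$.
\end{lemma}

\begin{proof}
The lowest height with a given value at $x$ corresponds to the
configuration $\mb 1\{z>x\}$. By monotonicity and the strong Markov
property at the rings of the bond $x$, it is enough to show that, from
this configuration, a drop by more than $k$ before time $Mt_N$ has
probability at most $e^{-c_0k}$. Consider the closed system on
$[x-k,x+k+1]$. Our configuration is its highest state with $k+1$
particles, so it stays above the stationary process. In the latter, if
$x-k$ is occupied or $x+k+1$ is empty, some particle lies at least $k$
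sites to the left of a hole. By (E1), \eqref{swap} and \eqref{visit}, this
happens before time $Mt_N$ with probability at most $e^{-c_0k}$. Otherwise
the closed and the infinite systems coincide, and the drop is at most $k$.
\end{proof}

\begin{lemma}\label{ordinary}
The following holds if $C_2$ is large. Let $x-y$ and $z-x$ belong to
$[\ell,2\ell]$, and let $(y,z)$ contain no bottleneck. From any state, the
closed system on $(y,z]$ reaches the set
$\{h(x)\ge\min[h(y),h(z)+z-x]-k\}$ before time $N^{1/(2\kappa)}-1$ with
probability at least $1-2^{-\lambda^2}$.
\end{lemma}

\begin{proof}
Outside this set there are more than $k$ particles in $(y,x]$ and more
than $k$ holes in $(x,z]$. By (E2), there are then a particle at $x'$ and
a hole at $y'\ge x'+k$, both at uncovered sites. Let
\[
\mu(u)=\tfrac12\Big\{\max_{u\le v\le z}V(v)+\min_{y<v\le u}V(v)\Big\}.
\]
This function is nonincreasing. We have $|V-\mu|\le S_*+K$ by (E4), and
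$|V-\mu|\le A$ at uncovered sites. By (E1), $\mu(x')-\mu(y')\ge4A$.
Truncate $\mu$ to the interval $[\mu(y')+2A,\mu(x')-2A]$. Proposition
\ref{relax} applies to $x',y'$ with $\Gamma=S_*+K+2A$. Summing over
$x',y'$, we find that the system is in the required set at time
$\lambda^{C_3}e^{S_*}$ with probability at least $1/2$, where $C_3$ does
not depend on $C_2$. Take $C_2=C_3+3$ and make $\lceil\lambda^2\rceil$
attempts.
\end{proof}

Let $x$ be a bottleneck. The \emph{closed block} is the closed system on
$(x-\ell,x+\ell]$ started from $\mb 1\{z\le x\}$. In the \emph{open block}
we also use the rightward clocks of the two end bonds to fill the first
site and to empty the last one, at most $\ell$ times each. Let $J_t$ be
the current through the bond $x$, and $T_x=(1-2\delta)\ell/c(x)$. The next
result is proved in Section \ref{sec6}.

\begin{proposition}\label{cap}
For both blocks, with probability at least $1-Ce^{-\Delta/2}$,
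\[
\sup_{t\le T_x}J_t<\ell\qquad\text{and}\qquad J_{T_x}\ge(1-3\delta)\ell .
\]
\end{proposition}

\subsection{The variational formula}
We prove the first assertion of Theorem \ref{t3}. The bounds below hold
with probability tending to one, for all $|x|\le MN$ and
$t_N/M\le t\le Mt_N$.

\smallskip\noindent{\it Upper bound.} Let $v$ be a root with $|v|\le MN$
and $c(v)\le MN^{-1/(2\kappa)}$. It is a bottleneck, and the number of
such roots is tight. Let $\tau_i$ be the first time at which
$h(v)=h_0(v)+i\ell$. Since $h(z)\le h(v)+(v-z)^+$, the height is dominated
by the open block started at time $\tau_i$, as long as the current of the
block is less than $\ell$. By Proposition \ref{cap}, given the past,
$\tau_{i+1}-\tau_i>T_v$ with probability $1-o(1)$. Hence
$h_t(v)\le h_0(v)+c(v)t+o(N)$, and
\begin{equation}\label{up}
h_t(x)\le h_0(v)+c(v)t+(v-x)^++o(N).
\end{equation}

\smallskip\noindent{\it Lower bound.} Let
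$g_t=\min_{t\le t'\le Mt_N}h_{t'}$. It is a height function, nondecreasing
in $t$, and $h_t-k\le g_t\le h_t$ by Lemma \ref{floor}. Choose a grid
$x_0<\dots<x_m$ with spacings in $[\ell,2\ell]$ and ends
$\mp MN+O(\ell)$, such that for every bottleneck $v$ in its range,
$v-\ell,v,v+\ell$ are grid points. Let $D_j=\ell/c(x_j)$ if $x_j$ is a
bottleneck and $D_j=N^{1/(2\kappa)}$ otherwise. By (E4), $D_j=o(t_N)$. We
claim that for $0<j<m$ and $D_j\le t\le Mt_N$ there is $t'\in[t-D_j,t)$
with
\begin{equation}\label{recur}
g_t(x_j)\ge\min\big\{g_{t'}(x_{j-1}),\,g_{t'}(x_{j+1})+x_{j+1}-x_j\big\}
-4\delta\ell-\ell\chi(j,t'),
\end{equation}
where $\chi\in\{0,1\}$, and $\chi=1$ for only $o(N/\ell)$ pairs $(j,t')$.

If $x_j$ is not a bottleneck, let $t'=\lceil t-D_j\rceil$. After time
$t'$, $h$ dominates the closed system on $(x_{j-1},x_{j+1}]$ with end
heights $g_{t'}(x_{j\pm1})$, started from its lowest state. By a union
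bound, the conclusion of Lemma \ref{ordinary} holds for all $j$, all
integer starting times and all numbers of particles. With Lemma
\ref{floor}, this gives \eqref{recur} with $\chi=0$.

If $v=x_j$ is a bottleneck, let $t'$ be the last multiple of $\delta T_v$
not exceeding $t-T_v$, and let $G$ be the minimum in \eqref{recur}. After
time $t'$, $h$ dominates the closed block with end heights $G$ and
$G-\ell$. Let $\chi(j,t')$ indicate that the event of Proposition
\ref{cap} fails for the block started at time $t'$. Then \eqref{recur}
holds. There are at most $N\lambda^C$ such pairs $(j,t')$, so the expected
number of failures is $o(N/\ell)$. This proves the claim.

We may assume that $x$ is a grid point. Iterate \eqref{recur} from
$(x,t)$, moving each time to a minimizing neighbor, until the path reaches
an end of the grid or the remaining time is less than $D_j$. Let $y$ be
the final point and $R$ the total length of the steps to the right. There
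are at most $(2R+3MN)/\ell$ steps, and no pair $(j,t')$ is used twice, so
\[
h_t(x)\ge h_0(y)+(1-8\delta)R-o(N).
\]
If $R\ge4MN$ or $y=x_0$, the right hand side is at least $h_0(x_0)-o(N)$.
If $y=x_m$, it is at least $h_0(x_m)+x_m-x-o(N)$.

In the remaining case there are $O(N/\ell)$ steps. Those which do not
start from a bottleneck use a time $o(t_N)$. Let $\nu$ be the number of
steps from bottlenecks, and let $v$ have the least capacity among these
bottlenecks. Then $\nu\ell\ge(1-o(1))c(v)t$. If a bottleneck is left
$\nu'$ times, its two grid edges are crossed at least $2\nu'-1$ times in
all, hence at least $\nu'-2$ times to the right. On the other edges we
count the crossings needed to go from $x$ to $v$ and then from $v$ to $y$.
As there are at most $\lambda^C$ bottlenecks,
\[
R\ge\nu\ell+(v-x)^++(y-v)^+-o(N).
\]
Since $h_0(y)+(y-v)^+\ge h_0(v)$, in all cases $h_t(x)+o(N)$ is at least
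\begin{equation}\label{low}
\min\Big\{h_0(x_0),\ h_0(x_m)+x_m-x,\
\min_v\big[h_0(v)+(1-o(1))c(v)t+(v-x)^+\big]\Big\},
\end{equation}
where $v$ runs over the bottlenecks of the grid.

On a compact subset of $(0,\infty)\times\bb R$, $\Psi_{\Pi_N}$ is bounded
in probability. Since $\rho_0$ is bounded away from $0$ and $1$,
$H_0(v)+(v-u)^+\to\infty$ as $|v|\to\infty$. For large $M$, with
probability close to one, the first two terms of \eqref{low} are therefore
irrelevant, and only the points of $\Pi_N$ in $[-M/2,M/2]\times[0,M]$
contribute to the infimum. Thus \eqref{up} and \eqref{low} match. The same
localization shows that $\Psi_{\Pi_N}$ converges in law to $\Psi_\Pi$.
Theorem \ref{t3} follows. \qed

\begin{proof}[Proof of Lemma \ref{env}]
For small $\gamma$, $\exp\{\kappa(V(x)+\gamma x)/2\}$ is a
supermartingale, and Doob's inequality gives (E1). Similarly, a rise of at
least $\Gamma$ starts at a given site with probability at most
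$e^{-\kappa\Gamma}$. By the strong Markov property, an interval of length
$5\ell$ contains $\lambda^2$ successive rises larger than $A$ with
probability at most $(5\ell e^{-\kappa A})^{\lambda^2}$. Such rises have
length $O(\lambda)$ by (E1), and (E2) follows.

A ramp starts at a given site with probability at most
$e^{-\kappa\Gamma_0}\le\lambda^C/N$. Let $Q$ be the product law whose
marginal has density $r_0^\kappa$ with respect to that of $P$. Under $Q$
the potential has a positive drift, which we may assume larger than
$2\gamma$. The linear lower bound in (E3) with $x=a$ forces
$b-a\le C\lambda$. The bound therefore fails for some $x,y$ with
$Q$-probability at most $ke^{-c_0\Delta}$. Changing measure at the
stopping time $b$, and using independence outside $[a,b]$, we get
\begin{equation}\label{irr}
P[\text{a ramp violating (E3) starts at }a]\le N^{-1}\lambda^Ce^{-c_0\Delta}.
\end{equation}
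This proves (E3).

Consider a ramp as in (E3). For $z\in(a,b]$ we have
$\mu_z=(V(a)+V(b))/2+O(\Delta)$ and $S_z=\Gamma_0/2+O(\Delta)$. The first
$z\in(a,b]$ with $V(z)\ge\mu_z$ is thus a root. By the linear lower bound,
any other root in $(a,b]$ would be within $O(\Delta)<k_0$ of it, which is
impossible. At a bottleneck $x$, both sums defining $S_x$, computed with
$V-V(x)$, are at least $e^{S_*-C}$. Hence there is no bottleneck in
$[a-9\ell,a]\cup[b,b+9\ell]$. Next, every bottleneck has a ramp starting
within distance $k$, by the choice of $\Gamma_0$. Finally, if
$V(v)-V(u)>2S_*+K$, a ramp starts at $u$, $v-u<k$ by (E1), and the root of
the ramp has $2S_x\ge V(v)-V(u)-K$. This proves (E4).

We compute the intensity of $\Pi_N$. Kesten's theorem \cite{Ke,Go} states
that, under \eqref{ell} and \eqref{tra}, the series
$\sum_{z\ge0}r_0\cdots r_{z-1}/p_z$ exceeds $y$ with probability
asymptotic to $C_Ky^{-\kappa}$, where $0<C_K<\infty$. This series is
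$\sum_{z\ge0}e^{V(z)}/p_z$, and $\sum_{z<0}e^{-V(z)}/q_z$ has the same
law. Define $S,\mu$ by
\[
N^{1/(2\kappa)}e^{S+\mu}=\sum_{z\ge k_0}\frac{e^{V(z)}}{p_z}\,,\qquad
N^{1/(2\kappa)}e^{S-\mu}=\sum_{z<-k_0}\frac{e^{-V(z)}}{q_z}\,.
\]
Outside an event of probability $o(1/N)$, these sums differ by $N^{o(1)}$
from those defining $S_z,\mu_z$, for $-k_0\le z\le0$. The event that $0$
is a root with $N^{1/(2\kappa)}c(0)\le y$ can thus be written, up to
errors $o(1)$ in $\mu$ and $S$, as
\begin{equation}\label{event}
\max_{-k_0\le z<0}V(z)<\mu\le0,\qquad
e^{-S}\,\Phi(V(z)-\mu:|z|\le k_0)\le y .
\end{equation}
It forces $S\pm\mu\ge-C$. Condition on the bonds in $[-k_0,k_0)$. The two
sums become independent, and $|V(\pm k_0)|=o(\lambda)$. By Kesten's
theorem, the conditional law of $(S,\mu)$, multiplied by
$Ne^{-\kappa(V(k_0)-V(-k_0))}$, has uniformly bounded mass on
$\{S\pm\mu\ge-C\}$ and converges weakly there to
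$2\kappa^2C_K^2e^{-2\kappa S}dS\,d\mu$. The factor
$e^{\kappa(V(k_0)-V(-k_0))}$ turns $P$ into $Q$. Under $Q$, the function
$\Phi$ in \eqref{event} converges almost surely, locally uniformly in
$\mu$, to $\Phi(V-\mu)$. By dominated convergence, $N$ times the
probability of the event tends to $C_*y^{2\kappa}$, where
\begin{equation}\label{Cstar}
C_*=\kappa\,C_K^2\,E_Q\int_{-\infty}^0\mb 1\Big\{\sup_{z<0}V(z)<\mu\Big\}\,
\Phi(V-\mu)^{-2\kappa}\,d\mu\ \in(0,\infty).
\end{equation}

These events, translated to sites more than $3k$ apart, are independent.
By \eqref{irr} and the proof of (E4), the expected number of pairs of them
occurring within distance $3k$ in $[-MN,MN]$ vanishes. The Chen--Stein
bound \cite[Theorem 1]{AGG} shows that the number of points of $\Pi_N$ in
a finite union of bounded rectangles is asymptotically Poisson with the
stated mean. Hence $\Pi_N$ converges to $\Pi$.
\end{proof}

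\section{Limit theorems for a tagged particle}

By \eqref{tag}, if the rescaled heights converge locally uniformly to a
profile with a unique zero, the rescaled position of the tagged particle
converges to this zero.

\begin{proof}[Proof of Theorem \ref{t2}]
The environment is stationary, and the limit in Theorem \ref{t1} depends
on the initial data only through $\rho$. Hence $H_s(u+\cdot)+\rho u$ has
the law of $H_s$ for each $u$. In particular, the monotone function $H_s$
maps $\bb R$ onto $\bb R$, and the probability that it equals $-\rho u$ on
a nontrivial interval does not depend on $u$. There are only countably
many such values, so this probability is zero by Fubini's theorem. Thus
$Z_s$ is well defined.

Represent the environments so that $V^n\to B$ almost surely, with
$n=\log t$. By Theorem \ref{t1}, $X_{t^s}/n^2\to Z_s$ in probability given
the environments. This proves the convergence in law, and the localization
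with $b_t(\xi)$ a quenched median of $X_t$.

Since $P[Z_1>u]=P[H_1(u)>0]=P[H_1(0)>\rho u]$, the variable $\rho Z_1$ has
the law of $H_1(0)$. It is symmetric, because reflection preserves
\eqref{rec} and reverses the current. By Lemma \ref{apriori},
$|H_1(0)|\le u$ as soon as $B$ has a rise and a fall larger than $2$ in
$[0,u]$. This gives an exponential tail bound. Finally, the derivative of
the stationary process $H_1(u)+\rho u$ is almost everywhere $\rho$ or
$\rho-1$. Its level sets are therefore Lebesgue null, and by Fubini's
theorem $H_1(0)$ has no atom.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Fix $t>0$. Almost surely the infimum defining $\Psi_\Pi(t,u)$ is attained,
and no point of $\Pi$ has $H_0(v)+ct=0$. Hence $\Psi_\Pi(t,\cdot)$ has a
unique zero, the minimum of $v+H_0(v)+ct$ over the points with
$H_0(v)+ct<0$. This is \eqref{Xlim}. For $\rho_0\equiv\rho$ and $t=1$, the
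zero exceeds $y$ if and only if no point has $c\le\rho v-(v-y)^+$. The
intensity of this region is
\[
C_*\int_0^{y/(1-\rho)}\big[\rho v-(v-y)^+\big]^{2\kappa}dv
=\frac{C_*(\rho y)^{1+2\kappa}}{(1+2\kappa)\rho(1-\rho)}\,.\qedhere
\]
\end{proof}

\section{Current through a bottleneck}\label{sec6}

This section is devoted to Proposition \ref{cap}; the argument covers both
blocks. Place the bottleneck at the origin and add a constant to $V$ so
that $\mu_0=0$. Write $S=S_0$, $T=T_0$, and $F\lesssim G$ for
$F\le N^{o(1)}G$. Thus $e^S=N^{1/(2\kappa)+o(1)}$ and $T\lesssim e^S$.
Let $[a,b]$ be the ramp given by (E4). By (E1), there are sites
\[
v^-<a<u^-<0<u^+<b<v^+
\]
within $O(\lambda)$ of the origin such that $V(u^\pm)$ and $V(v^\pm)$
equal $\pm2S/3+O(1)$. By (E3), $V\ge2S/3-O(\Delta)$ on $[u^+,v^+]$ and
$V\le-2S/3+O(\Delta)$ on $[v^-,u^-]$. Moreover, the resistances
\[
R^+=\sum_{u^+\le z<v^+}\frac{e^{V(z)}}{p_z}\,,\qquad
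R^-=\sum_{v^-\le z<u^-}\frac{e^{-V(z)}}{q_z}
\]
both equal $e^S(1+O(e^{-S/4}))$.

\subsection{A birth and death chain}
Let $\Lambda=[u^-,u^+]$, let $m$ be the number of particles in $\Lambda$
and $m_0$ its initial value. Let $\pi_m$ be the canonical measure on
$\Lambda$ and $\mc Z_m$ its partition function, which vanishes for
$m\notin[0,|\Lambda|]$. Set
\[
\alpha_m=e^{-S}\mc Z_{m-1}/\mc Z_m,\qquad\beta_m=e^{-S}\mc Z_{m+1}/\mc Z_m .
\]
By Newton's inequalities, $\alpha$ is strictly increasing and $\beta$ is
strictly decreasing. The chain with death rates $\alpha$ and birth rates
$\beta$ is reversible for the weights $\mc Z_m^2$. The stationary mean of
$\alpha$ is
\[
\bar c=e^{-S}\,\frac{\sum\mc Z_m\mc Z_{m+1}}{\sum\mc Z_m^2}
=e^{-S}\,\Phi(V(z):z\in\Lambda)=c(0)\,(1+o(\delta)),
\]
because by (E3) the sum of $e^{-|V|}$ over $\Lambda\setminus[-k_0,k_0]$ is
at most $e^{-c_0k_0}$.

Solving the Poisson equation for this chain, we find $\varphi$ with
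$\varphi(m_0)=0$ whose increments $d_m=\varphi(m)-\varphi(m-1)$ satisfy
$\alpha_m(1-d_m)+\beta_md_{m+1}=\bar c$. Subtracting consecutive equations
gives, for $1\le m\le|\Lambda|$,
\[
(\alpha_m-\alpha_{m-1})(1-d_m)-(\beta_{m-1}-\beta_m)d_m
=\beta_m(d_m-d_{m+1})+\alpha_{m-1}(d_m-d_{m-1}).
\]
At a maximum and at a minimum of $d$ this yields $0\le d_m\le1$. Extend
$\varphi$ to $\bb Z$ by constants. For $\theta=\pm\lambda^{1/2}/\ell$, let
\[
\psi(i,j)=\exp\theta\{j+\varphi(m_0+i-j)\},\qquad\omega=\bar c\,(e^\theta-1).
\]
Let $\nabla_1,\nabla_2$ be the unit forward differences in $i,j$. By
convexity, $e^{\theta d}-1\le d(e^\theta-1)$ for $d\in[0,1]$. Hence
\begin{equation}\label{super}
\beta_m\nabla_1\psi+\alpha_m\nabla_2\psi\le\omega\psi
\quad\text{at integer points with }m=m_0+i-j .
\end{equation}
Extend $\psi$ to $\bb R^2$ by bilinear interpolation.

\subsection{Rare configurations}
Let $\tau$ be the first time at which one of the following conditions
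fails:
\begin{itemize}
\item[(i)] there is at most one particle in $[u^+,v^+]$ and at most one
hole in $[v^-,u^-]$;
\item[(ii)] $\alpha_m,\beta_m\le e^{-7S/8}$;
\item[(iii)] $J_t<(1-\delta)\ell$.
\end{itemize}
Let $\mc T$ be the time spent in $[0,T]$ with a particle in $(u^+,v^+]$ or
a hole in $[v^-,u^-)$.

\begin{lemma}\label{rare}
With probability at least $1-N^{-c_0}$, conditions {\rm(i)} and {\rm(ii)}
hold on $[0,T]$ and $\mc T\le e^{S/2}$.
\end{lemma}

\begin{proof}
Let $\eta^+$ be the stationary closed system on $(-\ell,\ell]$ with
product law of densities $(1+e^{V(z)-S/20})^{-1}$. By \eqref{visit},
outside an event of probability $\lesssim e^{-S/20}$, it fills $[a,0]$ at
time zero, and up to time $T$ it has a particle at $a$, at most one
particle in $[u^+,v^+]$, and at most $30$ particles in
$\Lambda\cap\{V>S/10\}$. On this event $\eta_t\le\eta^+_t$ on $[a,\ell]$
for $t\le T$.

The $m$-th smallest value $V_{(m)}$ of $V$ on $\Lambda$ is then at most
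$S/10+C$. Every configuration with $m-1$ particles has a hole at one of
the $m$ lowest sites, so $m\mc Z_m\ge e^{-V_{(m)}}\mc Z_{m-1}$. This gives
$\alpha_m\le e^{-7S/8}$. The expected time during which $\eta^+$ has a
particle in $(u^+,v^+]$ is $\lesssim e^{S/3+S/20}$, and Markov's
inequality applies. Holes are treated in the same way on $(-\ell,b]$, with
the level $-S/20$.
\end{proof}

\subsection{Corrected currents}
Let $J(z)\in[0,2\ell]$ be the current through the bond $z$, and set
\[
i=\frac1{R^-}\sum_{v^-\le z<u^-}\frac{e^{-V(z)}}{q_z}J(z),\qquad
j=\frac1{R^+}\sum_{u^+\le z<v^+}\frac{e^{V(z)}}{p_z}J(z),\qquad F=\psi(i,j).
\]
Note that $\psi\lesssim1$ on $[-1,2\ell+1]^2$ and $e^{|\omega|T}\lesssim1$.
Put $\bar\eta=1-\eta$. Under (i), the drifts of $e^{V(z)}J(z)/p_z$ and of
$e^{-V(z)}J(z)/q_z$ in these sums are, respectively,
\[
e^{V(z)}\eta(z)-e^{V(z+1)}\eta(z+1),\qquad
e^{-V(z+1)}\bar\eta(z+1)-e^{-V(z)}\bar\eta(z),
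\]
so both sums telescope. Moreover, all the jumps which can change $j$ keep
it in one unit interval with integer ends, where $\psi(i,\cdot)$ is
affine. The same holds for $i$. Writing $\mc L$ for the generator of the
heights of the block, under (i) we get
\begin{equation}\label{LF}
\mc LF=\frac{e^{-V(u^-)}}{R^-}\bar\eta(u^-)\nabla_1\psi
+\frac{e^{V(u^+)}}{R^+}\eta(u^+)\nabla_2\psi+\mc R ,
\end{equation}
where $|\mc R|\lesssim e^{-S/3}\{\eta(v^+)+\bar\eta(v^-)\}$.

\begin{lemma}\label{drift}
With probability at least $1-N^{-c_0}$,
$\int_0^te^{-\omega s}(\mc LF-\omega F)\,ds<1$ for all
$t\le\tau\wedge T$.
\end{lemma}

\begin{proof}
We begin with a replacement estimate, along the lines of
\cite[Appendix 1.7]{KL}. Let $\pi(h)\propto\prod_zr_z^{-h(z)}$ on the
finite state space of the block, with $r_{\pm\ell}$ replaced by
$e^{-\lambda^2}$. Then $\min\pi\ge e^{-\ell^3}$. The interior jumps are
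reversible for $\pi$; call $D$ their Dirichlet form. A boundary jump
multiplies $\pi$ by $e^{\lambda^2}$. Since $x(y-x)\le y^2/4$, we have
$\<\phi,\mc L\phi\>_\pi\le-D(\phi)+Ce^{-\lambda^2}$ whenever
$\|\phi\|_{L^2(\pi)}=1$.

Let $\Lambda'$ be $\Lambda$ or $[b,\ell]$. Given the heights at the bonds
not contained in $\Lambda'$, $\pi$ is a canonical measure on $\Lambda'$.
Denote the conditional expectation by a bar. By (E3) and Lemma \ref{gap},
$\|\phi-\bar\phi\|^2\lesssim D(\phi)$. Let $G_s$ be functions such that
\begin{equation}\label{G}
\bar G_s=0,\qquad|G_s|\lesssim e^{-S/3},\qquad
\overline{G_s^2}\lesssim e^{-29S/24}.
\end{equation}
Expanding $\phi$ around $\bar\phi$ gives
$\<G_s\phi,\phi\>\lesssim e^{-29S/48}D(\phi)^{1/2}+e^{-S/3}D(\phi)$.
Therefore
\[
\<\phi,(\mc L+e^{S/10}G_s)\phi\>\lesssim e^{S/5-29S/24}=e^{-S-S/120}.
\]
The Feynman--Kac formula and Gronwall's lemma in $L^2(\pi)$ now give
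$\bb E_\pi\exp\{e^{S/10}\int_0^tG_s\,ds\}\le e$ for $t\le T$. From our
initial state, the probability that
$\int_0^tG_s\,ds>2\ell^3e^{-S/10}$ is thus at most $e^{1-\ell^3}$. By a
union bound over integer times,
\begin{equation}\label{repl}
\sup_{t\le T}\int_0^tG_s\,ds\le o(1)\quad\text{with probability at least }1-N^{-1}.
\end{equation}

We apply this to \eqref{LF}. The definition of $\pi_m$ gives
\[
e^{V(u^+)}\pi_m[\eta(u^+)]=e^S\alpha_m\,\pi_{m-1}[\bar\eta(u^+)].
\]
Under (ii), this identity for $m$ and for $m-1$ shows that
$\pi_m[\eta(u^+)]\le Ce^{S/8-2S/3}$ and
$e^{V(u^+)}\pi_m[\eta(u^+)]/R^+=\alpha_m+O(e^{-9S/8})$. Since $i,j,m$ do
not involve the bonds contained in $\Lambda$, the function
\[
G_s=e^{-\omega s}\,\mb 1\{\text{(ii)}\}\,\frac{e^{V(u^+)}}{R^+}
\big\{\eta(u^+)-\pi_m[\eta(u^+)]\big\}\nabla_2\psi
\]
satisfies \eqref{G}. In the time integral we may therefore replace the
second term of \eqref{LF} by $\alpha_m\nabla_2\psi$, at a cost $o(1)$.
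Likewise, the first term may be replaced by $\beta_m\nabla_1\psi$.

Before time $\tau$ there are at most $\ell-2k$ particles in $[b,\ell]$,
hence a hole in $[2k,\ell]$. By \eqref{swap} and (E1), the canonical mean
of $\eta(v^+)$ is then at most $e^{-\lambda^2}$. We multiply $\eta(v^+)$
by the indicator of this bound on the number of particles, center it, and
use \eqref{repl} with $\Lambda'=[b,\ell]$. With the symmetric argument on
$(-\ell,a]$, this shows that $\mc R$ contributes $o(1)$.

We are left with $\beta_m\nabla_1\psi+\alpha_m\nabla_2\psi-\omega\psi$.
When there is no particle in $(u^+,v^+]$ and no hole in $[v^-,u^-)$, $i$
and $j$ are integers and $m=m_0+i-j$, so this expression is nonpositive by
\eqref{super}. The other times contribute
$\lesssim e^{-7S/8}\mc T$, which vanishes by Lemma \ref{rare}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cap}]
Let $\tau'$ be the minimum of $\tau$, $T$ and the first time at which the
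integral in Lemma \ref{drift} reaches $1$, for either sign of $\theta$. By
Dynkin's formula, $\bb E[e^{-\omega\tau'}F_{\tau'}]\le2$. Now $j-J(0)$ and
$\varphi$ are $O(\lambda)$, and $\omega\tau'=\theta\bar c\,\tau'+O(1)$.
Thus $\bb E\exp\theta(J_{\tau'}-\bar c\,\tau')\le C$ for both signs, and
\[
\bb P\big[\,|J_{\tau'}-\bar c\,\tau'|\ge\delta\ell/2\,\big]\le Ce^{-\Delta/2}.
\]
Outside this event and the exceptional events of Lemmas \ref{rare} and
\ref{drift}, $\tau'=\tau\wedge T$. Since
$\bar c\,T=(1-2\delta+o(\delta))\ell$, conditions (i)--(iii) then all hold
at time $\tau'$. Hence $\tau>T$ and $J_T\ge(1-3\delta)\ell$.
\end{proof}

\section{Relaxation estimates}

We finish with the two estimates on closed systems used above. Consider an
interval of $L\ge2$ sites, a fixed number of particles and an environment
satisfying \eqref{ell}. Let $\pi$ be the canonical measure and $D$ the
Dirichlet form. Constants depend only on $\eps$. Note that
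$\min\pi\ge e^{-CL^2}$.

Both proofs rely on the following path. Let $x<y$, $\eta(x)=1$ and
$\eta(y)=0$. Let $u_1<\dots<u_l=y$ be the holes of $\eta$ in $(x,y]$, and
$u_0=x$. For $i=1,\dots,l$ in turn, move the hole at $u_i$ to $u_{i-1}$ by
nearest-neighbor jumps. This leads from $\eta$ to $\eta^{x,y}$ in $y-x$
steps. When the $i$-th hole is at $v\in[u_{i-1},u_i)$, the energy
$\sum V(z)\eta(z)$ has changed by
\begin{equation}\label{energy}
[V(u_{i-1})-V(x)]+[V(u_i)-V(v)] .
\end{equation}
The current configuration and $(x,u_{i-1},v,u_i,y)$ determine $\eta$, so
each jump belongs to at most $L^5$ paths. By Schwarz inequality,
\begin{equation}\label{path}
\sum\pi(\eta)\{\phi(\eta^{x,y})-\phi(\eta)\}^2\le CL^6e^{\Gamma}D(\phi),
\end{equation}
where the sum runs over the triples $(\eta,x,y)$ along whose path
\eqref{energy} is at most $\Gamma\ge0$.

\begin{proposition}\label{relax}
Let $x<y$ and $A>0$. Suppose that a nonincreasing function $\mu$ on
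$[x,y]$ satisfies $|V-\mu|\le\Gamma$, $V(x)\ge\mu(x)+A$ and
$V(y)\le\mu(y)-A$. Then, for every initial state and every $t>0$,
\[
\bb P[\eta_t(x)=1,\ \eta_t(y)=0]\le2Le^{-2A}+CL^5\big(e^{\Gamma+A}/t\big)^{1/2}.
\]
By reflection, the same holds for $x>y$ and $\mu$ nondecreasing.
\end{proposition}

\begin{proof}
Let $\mc E=\{\eta(x)=1,\eta(y)=0\}$. For $\eta\in\mc E$, let $x'$ be the
last occupied site of $[x,y)$ with $V\ge\mu+A$, and consider the path from
$\eta$ to $\eta^{x',y}$. If $v=u_{i-1}$, \eqref{energy} equals
$V(u_i)-V(x')\le\Gamma$. Otherwise $u_{i-1}+1$ and $u_i-1$ are occupied
sites of $(x',y)$, where $V<\mu+A$. Hence
\[
V(u_{i-1})\le\mu(x')+A+K\le V(x')+K,\qquad
V(u_i)\le\mu(v)+A+K\le V(v)+\Gamma+A+K .
\]
Thus \eqref{energy} never exceeds $\Gamma+A+2K$. At the end of the path,
$\pi(\eta)\le e^{-2A}\pi(\eta^{x',y})$, and the map
$\eta\mapsto\eta^{x',y}$ is at most $L$ to one. By \eqref{path}, every
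probability density $f$ satisfies
\[
\<f,\mb 1_{\mc E}\>_\pi\le2Le^{-2A}+CL^6e^{\Gamma+A}D(\sqrt f\,).
\]
Let $f_t$ be the density of $\eta_t$ and $F(t)=\bb P[\eta_t\in\mc E]$. The
entropy production bound gives
$\int_0^\infty D(\sqrt{f_t}\,)\,dt\le CL^2$. The average of $F$ over
$[t,t+T]$ is therefore at most $2Le^{-2A}+CL^8e^{\Gamma+A}/T$.

To remove the average we use an interpolation argument of Stein \cite{St}.
By reversibility, $F(z)=\<f_0,e^{z\mc L}\mb 1_{\mc E}\>_\pi$ is bounded by
$e^{CL^2}$ on $\operatorname{Re}z\ge0$. It is bounded by $1$ on the
positive axis. The three lines theorem gives $|F(z)|\le e^{CL^2|\arg z|}$,
and Cauchy's formula gives $|F'(t)|\le CL^2/t$. So $F(t)$ exceeds its
average by at most $CL^2T/t$. It remains to take
$T=L^3(te^{\Gamma+A})^{1/2}$.
\end{proof}

\begin{lemma}\label{gap}
If all the rises of $V$ in the interval, or all its falls, are at most
$\Delta$, then $\operatorname{Var}_\pi(\phi)\le CL^6e^{2\Delta}D(\phi)$.
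\end{lemma}

\begin{proof}
Let $m\ge1$ be the number of particles. Consider the standard chain which
removes a uniformly chosen particle and puts it back at a vacant site $z$,
chosen with probability proportional to $e^{-V(z)}$. It is reversible for
$\pi$. Take two configurations which differ by one particle, located at
$x$ in the first and at $y$ in the second, with $V(y)\le V(x)$. With
probability $1/m$ this particle is removed and the chains coalesce.
Otherwise remove the same particle from both. Each common vacancy is at
least as likely for the second chain as for the first. We can thus couple
them so that either they choose the same site or the first chooses $y$.
They then differ by at most one particle. By path coupling
\cite[Theorems 13.1 and 14.6]{LP}, the spectral gap is at least $1/m$. As
each transition between distinct states has probability at most $1/m$,
\[
\operatorname{Var}_\pi(\phi)\le\sum_{x<y}\ \sum_{\eta:\,\eta(x)=1,\,\eta(y)=0}
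\pi(\eta)\{\phi(\eta^{x,y})-\phi(\eta)\}^2 .
\]
If all rises are at most $\Delta$, \eqref{energy} is at most $2\Delta$,
and \eqref{path} completes the proof. The other case follows by
reflection.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGG} R. Arratia, L. Goldstein, L. Gordon, Two moments suffice for
Poisson approximations: the Chen--Stein method. Ann. Probab. 17 (1989).

\bibitem{BG} C. Bahadoran, H. Guiol, K. Ravishankar, E. Saada, Euler
hydrodynamics for attractive particle systems in random environment. Ann.
Inst. H. Poincar\'e Probab. Statist. 50 (2014).

\bibitem{BS} G. Barles, P. E. Souganidis, Convergence of approximation
schemes for fully nonlinear second order equations. Asymptotic Anal. 4
(1991).

\bibitem{BN} G. Bellettini, M. Novaga, Minimal barriers for geometric
evolutions. J. Differential Equations 139 (1997).

\bibitem{BL} J. Beltr\'an, C. Landim, A martingale approach to
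metastability. Probab. Theory Related Fields 161 (2015).

\bibitem{BE} R. A. Blythe, M. R. Evans, F. Colaiori, F. H. L. Essler,
Exact solution of a partially asymmetric exclusion model using a deformed
oscillator algebra. J. Phys. A 33 (2000).

\bibitem{CL} L. Chayes, T. M. Liggett, One dimensional nearest neighbor
exclusion processes in inhomogeneous and random environments. J. Stat.
Phys. 129 (2007).

\bibitem{Go} C. M. Goldie, Implicit renewal theory and tails of solutions
of random equations. Ann. Appl. Probab. 1 (1991).

\bibitem{GKS} I. Grigorescu, M. Kang, T. Sepp\"al\"ainen, Behavior
dominated by slow particles in a disordered asymmetric exclusion process.
arXiv:math/0303336.

\bibitem{JL} M. D. Jara, C. Landim, Quenched nonequilibrium central limit
theorem for a tagged particle in the exclusion process with bond disorder.
arXiv:math/0603653.

\bibitem{JP} M. Jara, J. Peterson, Hydrodynamic limit for a system of
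independent, sub-ballistic random walks in a common random environment.
arXiv:1410.4832.

\bibitem{JSI} R. Juh\'asz, L. Santen, F. Igl\'oi, Partially asymmetric
exclusion processes with sitewise disorder. arXiv:cond-mat/0607366.

\bibitem{Ke} H. Kesten, Random difference equations and renewal theory for
products of random matrices. Acta Math. 131 (1973).

\bibitem{KKS} H. Kesten, M. V. Kozlov, F. Spitzer, A limit law for random
walk in a random environment. Compositio Math. 30 (1975).

\bibitem{KL} C. Kipnis, C. Landim, \emph{Scaling Limits of Interacting
Particle Systems}. Springer, 1999.

\bibitem{KB} E. Koscielny-Bunde, A. Bunde, S. Havlin, H. E. Stanley,
Diffusion in the presence of random fields and transition rates: effect of
the hard-core interaction. Phys. Rev. A 37 (1988).

\bibitem{Kr} J. Krug, Phase separation in disordered exclusion models.
Braz. J. Phys. 30 (2000).

\bibitem{LY} H. Lacoin, S. Yang, Mixing time for the asymmetric simple
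exclusion process in a random environment. Ann. Appl. Probab. 34 (2024).

\bibitem{LS} C. Landim, C. G. Pacheco, S. Sethuraman, J. Xue, On a
nonlinear SPDE derived from a hydrodynamic limit in a Sinai-type random
environment. Ann. Appl. Probab. 33 (2023).

\bibitem{LP} D. A. Levin, Y. Peres, \emph{Markov Chains and Mixing Times},
2nd ed. AMS, 2017.

\bibitem{RB} R. Ramaswamy, M. Barma, Transport in random networks in a
field: interacting particles. J. Phys. A 20 (1987).

\bibitem{Sc} D. Schmid, Mixing times for the simple exclusion process in
ballistic random environment. Electron. J. Probab. 24 (2019).

\bibitem{Si} Ya. G. Sinai, The limiting behavior of a one-dimensional
random walk in a random medium. Theory Probab. Appl. 27 (1982).

\bibitem{St} E. M. Stein, \emph{Topics in Harmonic Analysis Related to the
Littlewood--Paley Theory}. Princeton University Press, 1970.

\bibitem{TB} G. Tripathy, M. Barma, Driven lattice gases with quenched
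disorder: exact results and different macroscopic regimes. Phys. Rev. E 58
(1998).

\end{thebibliography}

\end{document}
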